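\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\mh}{\mathrm{MHM}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Signs of Hirzebruch genera]{Signs of Hirzebruch genera of mixed Hodge modules on aspherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
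Arapura, Maxim and Wang conjectured that every graded piece of the de Rham complex of a mixed Hodge module on an aspherical projective manifold has non-negative Euler characteristic. We prove this for all projective varieties, singular or not, which are aspherical in the \'etale sense, and so for all aspherical projective varieties with good fundamental group. We also prove it for non-positively curved projective manifolds with residually finite fundamental group. The main step is to compare the hard Lefschetz theorem with the size of the torsion in the cohomology of finite coverings. As an application, we determine the sign of every coefficient of the degree of the Milnor-Hirzebruch class of a hypersurface whose singular locus is of this kind, with no assumption on monodromy.
\end{abstract}

\maketitle

\section{Introduction}

The Euler characteristic, the arithmetic genus and the signature of a complex projective manifold are values of a single polynomial, Hirzebruch's $\chi_y$-genus, and it is a classical question how they react to singularities. For a hypersurface $X=\{f=0\}$ in an algebraic manifold, Cappell, Maxim, Sch\"urmann and Shaneson \cite{CMSS} identified the correction term, the \emph{Milnor-Hirzebruch class} $\MC T_{y*}(X)$, with the Hirzebruch class of the vanishing cycles of $f$. They computed it in terms of Milnor fibers when the singular strata are simply-connected. When the singular locus has a large fundamental group, monodromy enters and their formula no longer applies. In this note we show that a different kind of information then becomes available: the signs of all coefficients of the degree of $\MC T_{y*}(X)$ are determined.

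\bigskip

We work in the following framework. Let $X$ be a complex projective variety, and let $\MC\in\mh(X)$ be an algebraic mixed Hodge module in the sense of Saito \cite{Sa0,Sa1}. Set
\begin{equation}\label{ep}
e^p(X,\MC):=\chi\big(X,gr^F_{-p}DR(\MC)\big)=\sum_j(-1)^j\dim Gr^p_FH^j(X,\MC).
\end{equation}
These integers are the coefficients of the degree of the Brasselet-Sch\"urmann-Yokura class \cite{BSY,Sch} of $\MC$:
\begin{equation}\label{degree}
\chi_y(X,\MC):=\int_X MHT_{y*}([\MC])=\sum_p e^p(X,\MC)\,(-y)^p .
\end{equation}
For Laurent polynomials $P$ and $Q$, we write $P\succeq Q$ if all coefficients of $P-Q$, as a Laurent polynomial in $-y$, are non-negative.

\begin{prob}
For which $X$ is $\chi_y(X,\MC)\succeq 0$ for every $\MC\in\mh(X)$?
\end{prob}

If $X$ is smooth of dimension $n$ and $\MC=\Q^H_X[n]$, the inequality says that
\begin{equation}\label{hopf}
(-1)^{n-p}\chi(X,\Omega^p_X)\geq 0\quad\text{for all } p.
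\end{equation}
The sum over $p$ is the inequality $(-1)^n\chi(X)\geq0$ of the Singer-Hopf conjecture, and the case $p=n$ is the inequality $\chi(X,K_X)\geq 0$ studied by Koll\'ar \cite{Ko}. The expected answer to the problem includes the following.

\begin{conj}[{Arapura-Maxim-Wang \cite[Conj.~1.3]{AMW}}]\label{AMW}
If $X$ is a projective manifold which is aspherical or has nef cotangent bundle, then $\chi_y(X,\MC)\succeq0$ for every $\MC\in\mh(X)$.
\end{conj}

Several cases are known. For arbitrary $\MC$, the inequality was deduced in \cite{AMW} from the generic vanishing theorem of Popa-Schnell \cite{PS} when $X$ has a finite morphism to an abelian variety. For constant coefficients, (\ref{hopf}) is due to Gromov \cite{Gro} for K\"ahler hyperbolic manifolds, and to Cao-Xavier \cite{CX} and Jost-Zuo \cite{JZ} when the K\"ahler form has a primitive of linear growth on the universal cover; see \cite{Ey} for variations of Hodge structure. The value at $y=-1$ is the Euler characteristic of a perverse sheaf. It is non-negative if the cotangent bundle is nef \cite{LMW}, and under suitable linearity hypotheses on the fundamental group \cite{AW,DW}.

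\bigskip

To state our results, assume that $X$ is connected. Let $\Gamma_i$ be the intersection of all subgroups of index at most $i$ in $\Gamma=\pi_1(X)$. It is a normal subgroup of finite index $d_i$. Let $X_i\to X$ be the corresponding covering, and let $\widehat X\to X$ be the covering defined by $\bigcap_i\Gamma_i$. Thus $\widehat X$ is the universal cover if $\Gamma$ is residually finite. Pull-backs of sheaves and cohomology classes to coverings are denoted by the same letters.

\begin{defn}\label{defA}
A class $h\in H^2(X;\Z)$ is \emph{virtually divisible} if there are arbitrarily large integers $N$ for which $h$ is divisible by $N$, modulo torsion, on some finite covering of $X$.

A class $h\in H^2(X;\R)$ has \emph{linear growth} if, for a triangulation of $X$, the lift to $\widehat X$ of a simplicial cocycle representing $h$ equals $\delta\theta$, where $|\theta(e)|\leq c\,(1+\mathrm{dist}(x_0,e))$ for all edges $e$, for some constant $c$ and base point $x_0$.

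We say that $X$ \emph{satisfies condition} (A) if the first Chern class of some ample line bundle is a real linear combination of virtually divisible classes and classes of linear growth.
\end{defn}

The main result of this note is the following.

\begin{thm}\label{main}
Let $X$ be a connected complex projective variety, possibly singular, which satisfies {\rm (A)}. This holds in each of the following cases:
\begin{enumerate}
\item[(a)] $X$ is a $K(\pi,1)$ for the \'etale topology;
\item[(b)] $X$ is aspherical and $\pi_1(X)$ is good in the sense of Serre;
\item[(c)] $X$ is smooth, has a Riemannian metric of non-positive sectional curvature, and $\pi_1(X)$ is residually finite;
\item[(d)] $X$ has a finite morphism to a variety satisfying {\rm (A)}, or is a projective abelian scheme over such a variety.
\end{enumerate}
Then for every $\MC\in\mh(X)$ we have
\begin{equation}\label{van}
\lim_{i\to\infty}\frac{\dim H^j(X_i,\MC)}{d_i}=0\qquad\text{for } j\neq0,
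\end{equation}
and for every $p$,
\begin{equation}\label{lim}
e^p(X,\MC)=\lim_{i\to\infty}\frac{\dim Gr^p_FH^0(X_i,\MC)}{d_i}\geq0 .
\end{equation}
In particular, $\chi_y(X,\MC)\succeq0$.
\end{thm}

Case (a) is the full analogue of the aspherical part of Conjecture \ref{AMW} in the \'etale topology. In cases (a) and (b) there is no hypothesis on curvature, on the Albanese map or on linear representations. These two cases follow from an estimate valid on every projective variety.

\begin{thm}\label{quant}
Let $X$ be a connected projective variety, $h$ the first Chern class of an ample line bundle, and $\MC\in\mh(X)$. There is a constant $c=c(X,h,\MC)$ with the following property. If $X'\to X$ is a covering of finite degree $d$ on which $h$ is divisible by $N\geq2$ modulo torsion, then
\[
\sum_{j\neq0}\dim H^j(X',\MC)\leq \frac{c\,d}{\log N}
\qquad\text{and}\qquad
e^p(X,\MC)\geq-\frac{c}{\log N}\quad\text{for all }p.
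\]
\end{thm}

Since $e^p(X,\MC)$ is an integer, a single covering with $N>e^c$ already gives $\chi_y(X,\MC)\succeq0$.

For hypersurfaces we obtain the following counterpart of \cite[Thm.~1.2]{CMSS}. Here $\MC IT_{y*}(X)$ is the intersection Milnor-Hirzebruch class of \cite[Sect.~3.4]{CMSS}. Both classes are regarded in the homology of the singular locus $X_{\rm sing}$.

\begin{thm}\label{hyp}
Let $f:M\to\C$ be an algebraic function on an algebraic manifold of dimension $n+1$, whose zero fiber $X$ is a reduced hypersurface. Assume that every connected component of $X_{\rm sing}$ is projective and satisfies {\rm (A)}. Then
\begin{equation}\label{hypineq}
(-1)^n\int\MC IT_{y*}(X)\ \succeq\ (-1)^n\int\MC T_{y*}(X)\ \succeq\ 0 .
\end{equation}
\end{thm}

\begin{remark}\label{short}
We do not prove Conjecture \ref{AMW} in full. We do not know whether every aspherical projective manifold satisfies (A), and our method says nothing about the nef cotangent case.
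\end{remark}

The proof has the same outline as Gromov's \cite{Gro}. By the hard Lefschetz theorem, it is enough to show that cup product with an ample class has small rank. Bhatt, Schnell and Scholze \cite{BSS} also used hard Lefschetz to prove generic vanishing on abelian varieties, and Di Cerbo and Lombardi \cite{DL} studied normalized Hodge numbers along towers of coverings by means of generic vanishing.

The key ingredient here is Proposition \ref{div}. If $h$ is divisible by $N$ on a covering of degree $d$ and cup product with $h$ has rank $r$ there, then the cone of this cup product has at least $N^r$ torsion classes. But the cone is described by an integer matrix of size proportional to $d$ with bounded columns, so it has at most exponentially many in $d$. The last bound is the elementary estimate usually attributed to Gabber, see \cite{So}. For classes of linear growth we combine the cut-off argument of \cite{CX,JZ} with L\"uck approximation. No $L^2$-Hodge theory is needed, and this is what allows arbitrary singularities and arbitrary mixed Hodge modules.

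\section{Background on Hirzebruch genera of mixed Hodge modules}

We recall the facts that we use; see \cite{Sa0,Sa1} and the survey \cite{Sch}. The variety $X$ is projective throughout this section.

An object $\MC\in\mh(X)$ has an underlying perverse sheaf $rat(\MC)$ of $\Q$-vector spaces, and a finite weight filtration whose graded pieces are polarizable pure Hodge modules. A module whose support lies in a closed subvariety is the direct image of a module on that subvariety. The complexes $gr^F_{-p}DR(\MC)\in D^b_{coh}(X)$ commute with proper direct images. Applied to the map to a point, this gives the second equality in (\ref{ep}).

Let $\pi:X'\to X$ be a covering of finite degree $d$. Then $X'$ is projective, $\pi$ is \'etale, and $\pi^*$ preserves ampleness. The functor $\pi^*$ on mixed Hodge modules is exact, preserves weights, and commutes with $gr^F_{-p}DR$. By the Riemann-Roch theorem for singular varieties, $\chi(X',\pi^*\mathcal F)=d\cdot\chi(X,\mathcal F)$ for every coherent sheaf $\mathcal F$ \cite[Ex.~18.3.9]{Fu}. Therefore
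\begin{equation}\label{mult}
e^p(X',\MC)=d\cdot e^p(X,\MC).
\end{equation}
Together with (\ref{ep}) this gives
\begin{equation}\label{err}
\Big|\,e^p(X,\MC)-\frac1d\dim Gr_F^pH^0(X',\MC)\Big|\leq\frac1d\sum_{j\neq0}\dim H^j(X',\MC).
\end{equation}

We need Saito's hard Lefschetz theorem.

\begin{thm}[{\cite[Thm.~5.3.1]{Sa0}}]\label{HL}
Let $\MC$ be a polarizable pure Hodge module on $X$, and let $h$ be the first Chern class of an ample line bundle. Then $h^j\cup:H^{-j}(X,\MC)\to H^j(X,\MC)(j)$ is an isomorphism for all $j\geq0$.
\end{thm}

For a bounded constructible complex $K$ of $\Q$-vector spaces on $X$, a class $h\in H^2(X;\R)$ and a finite covering $X'$, put
\[
r(X',K,h):=\operatorname{rank}\big(h\cup:H^*(X',K)_\R\to H^{*}(X',K)_\R\big),
\]
where $H^*$ is the sum over all degrees.

\begin{cor}\label{HLcor}
Let $\MC\in\mh(X)$, let $h$ be as in Theorem \ref{HL}, and let $K$ be the perverse sheaf underlying $\bigoplus_wGr^W_w\MC$. Then for every finite covering $X'$,
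\[
\sum_{j\neq0}\dim H^j(X',\MC)\leq 2\,r(X',K,h).
\]
\end{cor}

\begin{proof}
The long exact sequences of the weight filtration show that $\dim H^j(X',\MC)\leq\dim H^j(X',K)$. By Theorem \ref{HL} on $X'$, for $j\geq1$ the map $h\cup$ is injective on $H^{-j}(X',K)$, and $\dim H^j(X',K)=\dim H^{-j}(X',K)$.
\end{proof}

\section{Cup products on finite coverings}

Sections \ref{model}--\ref{linear} are topological. In them $K$ is any bounded constructible complex of $\Q$-vector spaces on the connected projective variety $X$.

\subsection{An integral cochain model}\label{model}
Choose a finite triangulation of $X$ such that the cohomology sheaves of $K$ are constant on the open simplices, and order its vertices. By \cite[Thm.~8.1.11]{KS} we may take $K$ to be a bounded complex of sheaves $K^b$ which are constant and finite-dimensional on each open simplex. Such a complex consists of vector spaces $K^b(\sigma)$, restriction maps $K^b(\sigma)\to K^b(\tau)$ for $\sigma$ a face of $\tau$, and differentials $d_K:K^b(\sigma)\to K^{b+1}(\sigma)$.

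The differentials and the restriction maps for proper faces all increase the integer $b+\dim\sigma$. By induction on this integer, we can choose lattices
\[
\Lambda^b(\sigma)\subset K^b(\sigma)
\]
of full rank which are preserved by all of these maps. We fix a basis of each lattice. The lattices are attached to simplices and not to strata, so the monodromy of $K$ need not be integral.

A finite covering $X'$ inherits the triangulation, the ordering of the vertices of each simplex, and the based lattices. Define
\[
C^m(X')=\bigoplus_{a+b=m}\ \bigoplus_{\sigma\subset X',\ \dim\sigma=a}\Lambda^b(\sigma),\qquad D=\delta+(-1)^ad_K,
\]
where $\delta$ is the simplicial coboundary formed with the restriction maps. Then $C^*(X')\otimes\Q$ is the \v Cech complex of $K$ for the covering by open stars of vertices, and it computes $H^*(X',K)$.

A simplicial $k$-cochain $u$ on $X'$ acts by the Alexander-Whitney formula
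\[
(u\cup\alpha)(v_0,\dots,v_{k+a})=u(v_0,\dots,v_k)\cdot\alpha(v_k,\dots,v_{k+a})|_{[v_0,\dots,v_{k+a}]},
\]
and
\begin{equation}\label{leibniz}
D(u\cup\alpha)=\delta u\cup\alpha+(-1)^ku\cup D\alpha .
\end{equation}
Integer cochains preserve $C^*(X')$. Hence $H^2(X';\Z)$ acts on the finitely generated abelian group $H^*(C(X'))$, and after tensoring with $\Q$ this action is the usual cup product.

For a $2$-cocycle $h$ on $X$, we form the cone of $h\cup$:
\begin{equation}\label{cone}
B^m(X')=C^{m+1}(X')\oplus C^m(X'),\qquad (\alpha,\beta)\mapsto(D\alpha+h\cup\beta,\,-D\beta).
\end{equation}
If $h$ is a real cocycle, we first tensor with $\R$. Writing $H=H^*(C(X'))$, the long exact sequence of the cone gives an exact sequence
\begin{equation}\label{ses}
0\to\coker(h\cup:H\to H)\to H^*(B(X'))\to\ker(h\cup:H\to H)\to0 .
\end{equation}

\subsection{Divisible classes and torsion}

\begin{lemma}\label{gabber}
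Let $T:\Z^k\to\Z^l$ be an integer matrix whose columns have Euclidean norm at most $A$, where $A\geq1$. Then $|\tors\coker T|\leq A^k$.
\end{lemma}

\begin{proof}
Let $s\leq k$ be the rank of $T$. By the Smith normal form, $|\tors\coker T|$ is the greatest common divisor of the $s\times s$ minors. Some such minor is non-zero, and its absolute value is at most $A^s$ by Hadamard's inequality.
\end{proof}

\begin{prop}\label{div}
For $h\in H^2(X;\Z)$ there is a constant $c_0=c_0(X,K,h)$ such that
\[
r(X',K,h)\leq\frac{c_0\,d}{\log N}
\]
for every covering $X'$ of finite degree $d$ on which $h$ is divisible by $N\geq2$ modulo torsion.
\end{prop}

\begin{proof}
Fix an integer cocycle on $X$ representing $h$, and form the complexes (\ref{cone}) with its lifts. Let $k$ be the rank of the free abelian group $B(X)=\bigoplus_mB^m(X)$. Let $A\geq1$ bound the norms of the columns of its differential.

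The group $B(X')$ has rank $kd$. The covering map identifies the star of each simplex of $X'$ with the star of its image in $X$. So each column of the differential $T$ of $B(X')$ has the same non-zero entries as a column of the differential of $B(X)$. Since $H^*(B(X'))$ is a subgroup of $\coker T$, Lemma \ref{gabber} yields
\begin{equation}\label{upper}
|\tors H^*(B(X'))|\leq A^{kd}.
\end{equation}

Now write $h=Nu+\tau$ in $H^2(X';\Z)$, with $\tau$ a torsion class. Put $H=H^*(C(X'))$ and $\overline H=H/\tors H$. The class $\tau$ acts as zero on $\overline H$. Hence $h\overline H=N\cdot u\overline H$, and $u\overline H$ is a free abelian group of rank $r=r(X',K,h)$. It follows that $\overline H/h\overline H$ contains the subgroup
\[
u\overline H/N u\overline H\simeq(\Z/N)^r .
\]
The surjection $H/hH\to\overline H/h\overline H$ has finite kernel, so $|\tors(H/hH)|\geq N^r$. By (\ref{ses}), the group $H/hH$ embeds in $H^*(B(X'))$. Comparing with (\ref{upper}), we get $N^r\leq A^{kd}$. The assertion follows with $c_0=k\log A$.
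\end{proof}

No bound on a cocycle representing $u$ is used in this proof. The constant is read off from the cocycle $h$ on $X$.

\begin{cor}\label{divcor}
If $h$ is virtually divisible, then $r(X_i,K,h)/d_i\to0$.
\end{cor}

\begin{proof}
Suppose that $h$ is divisible by $N$ modulo torsion on a finite covering $X'$, which we may take to be connected. For all large $i$ the covering $X_i$ dominates $X'$, so $h$ is divisible by $N$ modulo torsion on $X_i$. By Proposition \ref{div}, $\limsup_i r(X_i,K,h)/d_i\leq c_0/\log N$. Now let $N\to\infty$.
\end{proof}

\subsection{Classes of linear growth}\label{linear}

\begin{lemma}\label{funct}
Let $g:Y\to X$ be a continuous map of finite connected simplicial complexes. Then $g^*$ preserves virtually divisible classes and classes of linear growth. In particular, the latter notion depends neither on the triangulation nor on the chosen cocycle.
\end{lemma}

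\begin{proof}
For the first kind of class, pull back the finite coverings. For the second, note first that a change of cocycle changes $\theta$ by a bounded cochain. After subdividing $Y$, we may replace $g$ by a homotopic simplicial map. The preimage under $g_*$ of a subgroup of finite index has finite index, so $g$ lifts to a simplicial map $\widehat Y\to\widehat X$. This lift does not increase distances, so the pull-back of $\theta$ has linear growth. We return to the original triangulation of $Y$ by summing over the boundedly many edges into which each edge was subdivided.
\end{proof}

Put $G=\Gamma/\bigcap_i\Gamma_i$, and let $G_i$ be the image of $\Gamma_i$ in $G$. We use the approximation theorem of L\"uck \cite{Lu1}, in the form with complex coefficients due to Jaikin-Zapirain \cite{Ja}:

\smallskip
\emph{For a bounded complex of finitely generated free $\C[G]$-modules, the Betti numbers of the induced complexes over $\C[G/G_i]$, divided by $[G:G_i]$, converge to the $\ell^2$-Betti numbers of the complex.}
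\smallskip

\begin{prop}\label{lin}
If $h\in H^2(X;\R)$ has linear growth, then $r(X_i,K,h)/d_i\to0$.
\end{prop}

\begin{proof}
We use complex coefficients and the triangulation of Section \ref{model}, which is allowed by Lemma \ref{funct}. Let $C_{(2)}$ and $B_{(2)}$ be the complexes of square-summable cochains on $\widehat X$ defined by the formulae of Section \ref{model}. They are complexes of finitely generated Hilbert $G$-modules. They are given by the same matrices over $\C[G]$ as the complexes $C(X_i)$ and $B(X_i)$.

We first show that $h\cup$ is zero on the reduced cohomology of $C_{(2)}$. Write $h=\delta\theta$ on $\widehat X$ as in Definition \ref{defA}. For $R\geq1$, let $\rho_R$ be the function on vertices which is $1$ at distance at most $R$ from $x_0$, is $0$ at distance at least $2R$, and is an affine function of the distance in between. Put $\theta_R=\rho_R\cup\theta$. This cochain has finite support, and
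\[
\delta\theta_R=\delta\rho_R\cup\theta+\rho_R\cup h .
\]
We have $|\delta\rho_R|\leq1/R$, and $\delta\rho_R$ is supported within distance $2R+1$ of $x_0$. Since $\theta$ has linear growth, the cochains $\delta\theta_R$ are bounded uniformly in $R$. They converge pointwise to $h$. If $\alpha\in C_{(2)}$ is a cocycle, then (\ref{leibniz}) and dominated convergence give
\[
D(\theta_R\cup\alpha)=\delta\theta_R\cup\alpha\longrightarrow h\cup\alpha\quad\text{in }\ell^2 .
\]
So $h\cup\alpha$ lies in the closure of the coboundaries, as claimed.

Write $b$ for the sum of all Betti numbers and $b^{(2)}$ for the sum of all $\ell^2$-Betti numbers. The long sequence of reduced cohomology of the cone is weakly exact \cite[Thm.~1.21]{Lu2}. The claim just proved therefore gives $b^{(2)}(B_{(2)})=2\,b^{(2)}(C_{(2)})$. On the other hand, by (\ref{ses}),
\[
2\,r(X_i,K,h)=2\,b(C(X_i))-b(B(X_i)).
\]
Divide by $d_i$ and apply the approximation theorem to both terms on the right.
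\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{quant}]
Corollary \ref{HLcor} and Proposition \ref{div} give the first inequality, with $c=2c_0$. The second follows from the first and (\ref{err}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h=\sum_ka_kh_k$ be an ample class, where $a_k\in\R$ and each $h_k$ is virtually divisible or has linear growth. Let $K$ be as in Corollary \ref{HLcor}. Rank is subadditive, so
\[
r(X_i,K,h)\leq\sum_kr(X_i,K,h_k).
\]
By Corollary \ref{divcor} and Proposition \ref{lin}, the right-hand side is $o(d_i)$. Corollary \ref{HLcor} now gives (\ref{van}), and (\ref{err}) gives (\ref{lim}).

It remains to check (A) in the four cases.

(a) By definition, the cohomology of $X$ with finite locally constant coefficients is the continuous cohomology of its profinite fundamental group. Hence every class in $H^2(X;\Z/N)$ vanishes on some finite covering $X'$. The kernel of $H^2(X';\Z)\to H^2(X';\Z/N)$ is $N\cdot H^2(X';\Z)$. So every class in $H^2(X;\Z)$ is virtually divisible.

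(b) A group is good if its cohomology with finite coefficients agrees with that of its profinite completion \cite[I.2.6]{Se}. So an aspherical variety with good fundamental group falls under (a).

(c) Here $\widehat X$ is the universal cover, a Cartan-Hadamard manifold. Integration along geodesics from a base point shows that every bounded closed $2$-form on it has a primitive of at most linear growth \cite{CX}. Integrating over the simplices of a smooth triangulation, we see that every class in $H^2(X;\R)$ has linear growth.

(d) A finite morphism pulls back ample classes to ample classes, so the first assertion follows from Lemma \ref{funct}. Let $g:X\to S$ be a projective abelian scheme. Choose a relatively ample line bundle $L$ which is symmetric and is trivial along the zero section. Multiplication by $N$ is a finite covering $X\to X$, and it pulls back $L$ to $L^{\otimes N^2}$. Hence $c_1(L)$ is virtually divisible. If $h_S$ is an ample class on $S$ as in (A), then $c_1(L)+m\,g^*h_S$ is ample for large $m$. It has the required form by Lemma \ref{funct}.
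\end{proof}

\subsection{Examples}

\begin{example}\emph{Towers of fibrations.}
Let $X$ be obtained from a point by a sequence of smooth projective morphisms whose fibers are connected curves of positive genus or abelian varieties. Then $X$ is aspherical. Its fundamental group is an iterated extension of surface groups and free abelian groups, so it is good; see \cite[I.2.6]{Se} and \cite{GJZ}. Theorem \ref{main} therefore applies to iterated Kodaira fibrations, to all their subvarieties, and to all finite ramified coverings of these.
\end{example}

\begin{example}\emph{Locally symmetric varieties and Kuga families.}
A compact quotient of a bounded symmetric domain by a torsion-free lattice satisfies (c), since finitely generated linear groups are residually finite. By (d), so does every projective family of abelian varieties over it, in the sense that it satisfies (A). In this example the two kinds of classes in Definition \ref{defA} are used together.
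\end{example}

\begin{example}\emph{Asphericity is more than is needed.}
Suppose that $\Gamma$ is good and that some ample class $h$ vanishes on $\pi_2(X)$. Then $h$ comes from $H^2(\Gamma;\Z)$. Its reduction modulo $N$ comes from a finite quotient of $\Gamma$, so it vanishes on a finite covering. Thus $X$ satisfies (A). Also, (A) is preserved under products, by Lemma \ref{funct}.
\end{example}

\section{Milnor-Hirzebruch classes of complex hypersurfaces}

We keep the notation of Theorem \ref{hyp}. Let
\[
\psi=\Psi^H_f(\Q_M^H[n+1]),\qquad \varphi=\Phi^H_f(\Q^H_M[n+1])
\]
be the nearby and vanishing cycle modules in $\mh(X)$. The module $\varphi$ is supported on $X_{\rm sing}$.

Since $X$ is a hypersurface, $\Q^H_X[n]$ is a mixed Hodge module. It has $IC^H_X$ as a quotient \cite[Sect.~4.5]{Sa1}. The kernel $\kappa$ is supported on $X_{\rm sing}$. In the Grothendieck group of $\mh(X)$ we have
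\[
[\psi]=[\varphi]+[\Q^H_X[n]]=[\varphi]+[\kappa]+[IC^H_X].
\]
By \cite[Sect.~3.1 and 3.4]{CMSS}, the virtual Hirzebruch class of $X$ is $(-1)^nMHT_{y*}([\psi])$, and the two localized classes are
\begin{equation}\label{classes}
\begin{split}
\MC T_{y*}(X)&=(-1)^nMHT_{y*}([\varphi]),\\
\MC IT_{y*}(X)&=(-1)^nMHT_{y*}([\varphi]+[\kappa]).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{hyp}]
Regard $\varphi$ and $\kappa$ as mixed Hodge modules on $X_{\rm sing}$. Theorem \ref{main}, applied to each connected component, gives $\chi_y(X_{\rm sing},\varphi)\succeq0$ and $\chi_y(X_{\rm sing},\kappa)\succeq0$. Now use (\ref{degree}) and (\ref{classes}).
\end{proof}

\begin{example}\emph{Isolated singularities.}
A point satisfies (A). In this case the second inequality in (\ref{hypineq}) expresses the fact that the coefficients are the dimensions of the spaces $Gr_F^pH^n(F_x;\C)$, summed over the Milnor fibers $F_x$ of the singular points.
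\end{example}

\begin{example}\emph{A rational singular locus.}
Some hypothesis on $X_{\rm sing}$ is necessary. Take $M=\mathbb P^1\times\C^2$ and $f=uv$, where $u,v$ are the coordinates on $\C^2$. Then $n=2$ and $X_{\rm sing}=\mathbb P^1$. The Milnor fiber has $H^1$ of rank one and type $(1,1)$. Hence
\[
\int\MC T_{y*}(X)=-(-y)(1-y)=-(-y)-(-y)^2 ,
\]
and both coefficients are negative.
\end{example}

\begin{remark}\emph{The spectral refinement.}
The semisimple part $T_s$ of the monodromy acts on $\varphi$ with finite order. It splits $gr^F_{-p}DR(\varphi)$ into eigen-summands, compatibly with pull-back to coverings. So (\ref{mult}) and (\ref{err}) hold for each eigenvalue separately, and (\ref{van}) gives
\[
\sum_j(-1)^j\dim Gr_F^pH^j(X_{\rm sing},\varphi)_\lambda\geq0
\]
for all $p$ and all eigenvalues $\lambda$ of $T_s$. Thus, under the hypotheses of Theorem \ref{hyp}, the Hodge spectrum of the global vanishing cohomology has non-negative multiplicities, as it does for isolated singularities.
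\end{remark}

\section{Geometric consequences and concluding remarks}

For a pure-dimensional projective variety $Z$, let $I\chi_y(Z)$ be the $\chi_y$-genus of its intersection cohomology. Then $I\chi(Z)=I\chi_{-1}(Z)$ is the intersection cohomology Euler characteristic. By Saito's Hodge index theorem \cite[Thm.~5.3.2]{Sa0}, $I\chi_1(Z)$ is the Goresky-MacPherson signature $\sigma(Z)$. (The corresponding identity of homology classes has been proved by Tan \cite{Tan}.) Note that $P\succeq0$ implies $|P(1)|\leq P(-1)$, and that $P\succeq0$ and $P(-1)=0$ imply $P=0$.

\begin{cor}\label{sub}
Let $Z$ be a projective variety of pure dimension $m$ with a finite morphism to a variety satisfying {\rm (A)}. Then
\[
(-1)^mI\chi_y(Z)\succeq0\qquad\text{and}\qquad|\sigma(Z)|\leq(-1)^mI\chi(Z).
\]
If $I\chi(Z)=0$, then $I\chi_y(Z)=0$. If $Z$ is a local complete intersection, then also $(-1)^m\chi_y(Z)\succeq0$. If $Z$ is smooth, then $(-1)^{m-p}\chi(Z,\Omega_Z^p)\geq0$ for all $p$.
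\end{cor}

\begin{proof}
Each connected component of $Z$ satisfies (A), by case (d) of Theorem \ref{main}. Apply that theorem to $IC^H_Z$. For a local complete intersection, apply it also to $\Q^H_Z[m]$, which is then a mixed Hodge module.
\end{proof}

For degenerations we obtain a monotonicity statement, which bounds the jump of the signature by the jump of the Euler characteristic.

\begin{cor}
In the situation of Theorem \ref{hyp}, assume that $f$ is a projective morphism, and let $X_t$ be a nearby smooth fiber. Then
\[
(-1)^n\chi_y(X_t)\ \succeq\ (-1)^n\chi_y(X)\ \succeq\ (-1)^nI\chi_y(X),
\]
and
\[
|\sigma(X_t)-\sigma(X)|\leq(-1)^n\big(\chi(X_t)-I\chi(X)\big).
\]
Moreover, if $\chi(X_t)=\chi(X)$, then $\chi_y(X_t)=\chi_y(X)$.
\end{cor}

\begin{proof}
The degree of the virtual Hirzebruch class of $X$ is $\chi_y(X_t)$; see \cite[Sect.~3.1]{CMSS}. So the degrees of $\MC T_{y*}(X)$ and $\MC IT_{y*}(X)$ are $\chi_y(X_t)-\chi_y(X)$ and $\chi_y(X_t)-I\chi_y(X)$. The first assertion is then (\ref{hypineq}). The other two follow by evaluating at $y=\pm1$.
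\end{proof}

\begin{remark}
The proof of Theorem \ref{main} uses condition (A) only to show that $r(X_i,K,h)=o(d_i)$. This is a statement about group cohomology whenever $h$ comes from $H^2(\Gamma;\Z)$, as it does if $X$ is aspherical. Suppose it held for every such class $h$ and every residually finite $\Gamma$. Then our argument would prove Conjecture \ref{AMW} for all aspherical projective manifolds with residually finite fundamental group. We have not been able to decide whether it does.
\end{remark}

\end{document}
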